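\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\HH}{\mathcal H}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\epsilon}
\newcommand{\p}{\partial}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Per}{Per}

\begin{document}

\title{Plane-like minimal surfaces in random media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the perimeter weighted by an isotropic Poisson medium in $\R^n$, with disorder of arbitrary strength. For $n\ge6$ we prove that in each direction there is almost surely an entire minimizer, whose height above a hyperplane has bounded moments. For $n=3,4,5$ we bound the roughness exponent by $(5-n)/4$. The proof treats minimizers as almost minimizers of the Euclidean perimeter at large scales, and adapts the two-scale improvement of flatness of De Silva and Savin.
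\end{abstract}
\maketitle

\section{Introduction}

We are concerned with minimizers of the weighted perimeter
\begin{equation}\label{E}
E(F,U):=\int_{\p^*F\cap U}a\,d\HH^{n-1},
\end{equation}
where $F\subset\R^n$, $n\ge3$, has locally finite perimeter and the weight is random:
\begin{equation}\label{a}
a(x):=\min_{p\in\Pi}f(x-p).
\end{equation}
Here $\Pi$ is a Poisson process of constant intensity, and $f$ is a radial $C^2$ function with $1\le f\le\Lambda$ and $f=\Lambda$ outside $B_1$. The medium is thus a homogeneous material with weak spots at the points of $\Pi$. The intensity and the contrast $\Lambda$ are arbitrary.

For periodic weights, Caffarelli and de la Llave \cite{CL} found an entire minimizer within bounded distance of every hyperplane. In a random medium it is not clear that there is any entire minimizer besides $\emptyset$ and $\R^n$. In the plane this is the problem of bigeodesics in first passage percolation. On $\Z^n$ it is the problem of non-constant ground states of the disordered ferromagnet, see Newman \cite{N}. The physical prediction \cite{HH,F} is that an interface which is not pinned by a lattice is localized exactly when its dimension exceeds $4$, that is when $n\ge6$.

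Localization has been proved in two settings. Bassan, Gilboa and Peled \cite{BGP}, following work of Bovier and K\"ulske \cite{BK} on graphs, obtained it on $\Z^n$, $n\ge4$, for sufficiently concentrated weights and interfaces parallel to a coordinate hyperplane. There the interface is held in place by the lattice. Dembin, Elboim, Hadas and Peled \cite{DEHP} treated graphs whose energy is the Dirichlet energy plus a random potential. They proved localization for $n\ge6$, and for $n\le5$ they proved delocalization together with the upper bound $(5-n)/4$ for the roughness exponent. For geodesics in isotropic Poisson media, the bound $3/4$ is due to Howard and Newman \cite{HN}. We know of no earlier localization result for true minimal surfaces at strong disorder, or in the absence of lattice pinning.

In this paper we prove the predicted localization for the medium \eqref{a}. Our starting point is the way in which De Silva and Savin \cite{DS1,DS2} treat almost minimizers. They observe that an improvement of flatness needs no equation at small scales. If an $\eps$-flat configuration minimizes the energy in one ball up to an error $\sigma\le\eps^C$, then it obeys the comparison principle on neighborhoods of definite size, and this is enough. A minimizer of \eqref{E} has mean curvature of order one. We show nevertheless that, in a typical ball of radius $r$, it minimizes a coarse-grained Euclidean perimeter up to a relative error $r^{-\theta}$. The outcome is a large-scale regularity theory in the spirit of \cite{AL,AS}, with a roughness exponent strictly below $1$.

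To lower the exponent we deform the medium by a volume preserving flow, which leaves its law unchanged. The idea of playing such a deformation against the concentration of the minimal energy is taken from \cite{DEHP}, where a vertical shift produces exactly the Laplacian of the height. The area has no such identity. We use instead the bending displacement of Kirchhoff's plate theory, and the regularity theory turns the resulting relation into a perturbation of the Laplace equation.

We write $x=(x',x_n)$ and call the $x'$ directions horizontal.

\begin{defn}
A set $F$ is a minimizer in an open set $\Omega$ if $E(F,U)\le E(F',U)$ whenever $U$ is open and $F\triangle F'\Subset U\Subset\Omega$. It is an entire minimizer if $\Omega=\R^n$.
\end{defn}

\begin{thm}\label{main}
Let $n\ge6$. There is a random set $F$, defined jointly with $\Pi$, which is almost surely an entire minimizer. The law of $(\Pi,F)$ is invariant under horizontal translations, and
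$$H:=\inf\big\{t>0:\ F\text{ agrees with }\{x_n<0\}\text{ in }\{|x'|<1,\ |x_n|>t\}\big\}$$
has finite moments of all orders.

In particular, for each unit vector $\nu$ there is almost surely an entire minimizer $F$ such that, for every $\delta>0$ and some random $C_\delta<\infty$,
$$\{x\cdot\nu<-C_\delta(1+|x|)^\delta\}\subset F\subset\{x\cdot\nu<C_\delta(1+|x|)^\delta\}.$$
\end{thm}

We deduce this from an estimate in finite volume. Let $N$ be a power of $2$ and $\T:=(\R/N\Z)^{n-1}$. Take a Poisson process $\Pi$ on $(\R/N\Z)^n$ and lift it to $\T\times\R$, with $a=\Lambda$ if $\Pi$ is empty. A set $F\subset\T\times\R$ is \emph{admissible} if it agrees with $\{x_n<0\}$ for large $|x_n|$. A \emph{periodic minimizer} is an admissible set of least total energy, considered up to translation by multiples of $Ne_n$. We always choose it so that the law of $(\Pi,F)$ is invariant under all translations. Its mean height $\bar h$ is defined by $|F\setminus\{x_n<\bar h\}|=|\{x_n<\bar h\}\setminus F|$.

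\begin{thm}\label{per}
Let $F$ be a periodic minimizer, $n\ge3$, $p\ge1$ and $\zeta>\max\{0,(5-n)/4\}$. Then
\begin{equation}\label{rough}
\EE\big(\osc\{x_n:\ x\in\p F,\ |x'|\le r\}\big)^p\le Cr^{\zeta p},\qquad1\le r\le N.
\end{equation}
If $n\ge6$, then
\begin{equation}\label{local}
\EE\sup\{|x_n-\bar h|^p:\ x\in\p F,\ |x'|\le1\}\le C.
\end{equation}
The constants do not depend on $N$ or $r$.
\end{thm}

The regularity theory also gives a Bernstein theorem: for $n\le7$ every nontrivial entire minimizer has an asymptotic direction (Theorem \ref{bern}). Our proofs use the rotation invariance of the medium and do not cover models on $\Z^n$. We do not address the expected nonexistence for $n\le5$.

Section 2 establishes the almost minimality, and Section 3 the improvement of flatness. In Section 4 we derive the linearized equation and prove Theorem \ref{per}. The consequences for entire minimizers are gathered in Section 5.

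\section{Almost minimality at large scales}

In this section we compare $E$ with a multiple of the Euclidean perimeter.

\smallskip

{\bf Notation.} We set $d:=n-1$ and $\Gamma:=\p F$. Balls in $\R^n$ are denoted by $B_r$ and horizontal balls by $\mathcal B_r$. The norm $\|\cdot\|_p$ is that of $L^p$ of the probability space. Constants $c,C$ depend only on $n$, $f$ and the intensity. The constant implicit in $\lesssim$ may also depend on $p$ and on other exponents, but never on $N$ or on a scale.

\subsection{Basic estimates}
Since $1\le a\le\Lambda$, a minimizer is a quasi-minimizer of the perimeter. After a change on a null set we have $\HH^d(\Gamma\setminus\p^*F)=0$, and the standard density estimates hold at $x\in\Gamma$:
\begin{equation}\label{dens}
|B_r(x)\cap F|,\ |B_r(x)\setminus F|\ge cr^n,\qquad cr^d\le\HH^d(\Gamma\cap B_r(x))\le Cr^d.
\end{equation}
Let $u\in BV$ and let $\varphi$ be Lipschitz with compact support, both with values in $[0,1]$. Comparing $F$ with the level sets of $\one_F+\varphi(u-\one_F)$, we find
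\begin{equation}\label{comp}
\int\varphi a|D\one_F|\le\int\varphi a|Du|+\Lambda\int|\nabla\varphi|\,|u-\one_F|.
\end{equation}

Periodic minimizers exist, and they satisfy
\begin{equation}\label{size}
\HH^d(\Gamma)\le\Lambda N^d,\qquad\osc_\Gamma x_n\le CN.
\end{equation}
To see this, minimize under the constraint $\Gamma\subset\{|x_n|\le t\}$. A horizontal plane gives the first bound. Every horizontal slice between the lowest and the highest point of $\Gamma$ meets $\Gamma$, since otherwise we could discard the part of $\Gamma$ on one side of the slice. The second bound now follows from \eqref{dens} in balls of radius $N/4$. By vertical periodicity, the minimum is therefore independent of $t$ for large $t$. If $F_0(\Pi)$ is a measurable choice of minimizer and $U$ is an independent uniform point of $(\R/N\Z)^n$, then $U+F_0(\Pi-U)$ is a translation invariant choice.

\subsection{The cell problem}
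In the next lemma $\Pi$ is the Poisson process in $\R^n$.

\begin{lem}\label{cell}
For each $w\ge1$ there is $\gamma(w)\in[1,\Lambda]$ with the following property. For every $q\in\R^n$ there are a smooth stationary function $\chi_q$ and a stationary vector field $\xi_q$ such that
$$\EE\big[a|q+\nabla\chi_q|+w^{-1}|\chi_q|\big]\le(\gamma(w)+w^{-1})|q|,$$
$$|\xi_q|\le a|q|,\qquad|\dv\xi_q|\le w^{-1}|q|,\qquad\EE\,\xi_q=\gamma(w)q.$$
\end{lem}

\begin{proof}
We may take $|q|=1$. Let $\gamma(w)$ be the infimum of $\EE[a|q+\nabla\chi|+w^{-1}|\chi|]$ over the linear span of mollified bounded stationary functions $\chi$. It does not depend on $q$, by isotropy. It lies in $[1,\Lambda]$, because $\EE\nabla\chi=0$.

The infimum is the distance from $(q,0)$ to a subspace of a weighted $L^1$ space. By the Hahn--Banach theorem there are stationary $\xi,g$ with $|\xi|\le a$, $|g|\le w^{-1}$, $\EE\,\xi\cdot q=\gamma(w)$ and $\EE[\xi\cdot\nabla\chi+g\chi]=0$ for all $\chi$. The last identity says that $\dv\xi=g$. For any unit vector $e$ it also gives $\EE\,\xi\cdot e\le\EE[a|e+\nabla\chi|+w^{-1}|\chi|]$. Hence $|\EE\,\xi|\le\gamma(w)$, and so $\EE\,\xi=\gamma(w)q$.
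\end{proof}

\subsection{Good balls}
Put $\theta:=1/(10n)$. To a radius $r$ we attach the lengths
$$\ell:=r^{1-\theta},\qquad m:=r^{1-3\theta},\qquad w:=r^{1-5\theta},\qquad\rho:=r^{1-6\theta}$$
and the constant $\gamma_r:=\gamma(w)$. We write $v_\ell$ for the convolution of $v$ with a standard even mollifier supported in $B_\ell$. Let $\mathcal W$ be the class of functions $\varphi\ge0$ that vanish outside $B_r$ and satisfy $|\nabla\varphi|\le1/r$.

\begin{prop}\label{good}
There is an event of probability at least $1-Ce^{-\sqrt r}$, determined by $\Pi\cap B_{r+1}$, on which the following holds with $\sigma:=Cr^{-\theta}$. Let $\varphi\in\mathcal W$, $v\in BV(B_{2r};[0,1])$ and $V:=r^d+|Dv|(B_{2r})$. Then
\begin{equation}\label{L}
\int\varphi a|Dv|\ge\gamma_r\int\varphi|\nabla v_\ell|-\sigma V,
\end{equation}
and there is $u\in BV(B_r;[0,1])$ such that
\begin{equation}\label{U}
\int\varphi a|Du|+\frac\Lambda r\int_{B_r}|u-v|\le\gamma_r\int\varphi|Dv|+\sigma V.
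\end{equation}
\end{prop}

\begin{proof}
We may assume that $r$ is large. For $0<t\le1$ let
$$J_t(\varphi,v):=\inf\Big\{\int\varphi a|Du|+t\int_{B_r}|u-v|:\ u\in BV(B_r;[0,1])\Big\}.$$
We first bound the expectation for fixed $\varphi$ and $v$. Only the values of $v$ in $B_{3r/2}$ will enter. Let $\psi_k$ be a partition of unity with $\psi_k$ supported in $B_m(x_k)$, $|\nabla\psi_k|\le C/m$, and bounded overlap.

\smallskip

{\it Step 1: upper bound.} Let $q_k:=\nabla v_\ell(x_k)$ and $u:=v_\ell+\sum\psi_k\chi_{q_k}$. Then
$$\nabla u=\sum\psi_k(q_k+\nabla\chi_{q_k})+\sum\psi_k(\nabla v_\ell-q_k)+\sum\chi_{q_k}\nabla\psi_k.$$
We have $|\nabla v_\ell|\le C/\ell$, $|D^2v_\ell|\le C/\ell^2$ and $\EE|\chi_{q_k}|\le Cw/\ell$. Therefore
$$\EE\int\varphi a|\nabla u|\le\gamma_r\int\varphi|\nabla v_\ell|+Cr^n\Big(\frac m{\ell^2}+\frac w{m\ell}+\frac1{w\ell}\Big),$$
and $\EE\int_{B_r}|u-v|\le C\ell V+Cr^nw/\ell$. Truncating $u$ to $[0,1]$, we get
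\begin{equation}\label{EU}
\EE J_{\Lambda/r}(\varphi,v)\le\gamma_r\int\varphi|\nabla v_\ell|+Cr^{-\theta}V.
\end{equation}

\smallskip

{\it Step 2: lower bound.} Let $\tilde\varphi:=(\varphi-2\ell/r)^+$ and $g:=(\tilde\varphi\,\nabla v_\ell/|\nabla v_\ell|)_\ell$, with $0/0=0$. Then $\int g\cdot Dv=\int\tilde\varphi|\nabla v_\ell|$ and $|\nabla g|\le C/\ell$. The vectors $q_k:=g(x_k)$ satisfy $|q_k|\le\varphi$ in $B_m(x_k)$. Hence $\xi:=\sum\psi_k\xi_{q_k}$ satisfies
$$|\xi|\le\varphi a,\qquad|\dv\xi|\le\frac1w+\frac Cm\le\frac2w,\qquad|\EE\,\xi-\gamma_rg|\le C\frac m\ell.$$
For every $u$,
$$\int\varphi a|Du|+\frac2w\int_{B_r}|u-v|\ge-\int u\dv\xi+\int(u-v)\dv\xi=-\int v\dv\xi.$$
The right hand side does not involve $u$, and its expectation is $\int\EE\,\xi\cdot Dv$. Thus
\begin{equation}\label{EL}
\EE J_{2/w}(\varphi,v)\ge\gamma_r\int\varphi|\nabla v_\ell|-Cr^{-\theta}V.
\end{equation}

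\smallskip

{\it Step 3: concentration.} A change of $\Pi$ in one unit cube changes $J_t$ by at most $C$, because we may set $u=0$ in a ball of radius $C$ around the cube. There are $Cr^n$ relevant cubes. By the bounded differences inequality,
\begin{equation}\label{conc}
\mathbb P\big(|J_t-\EE J_t|>r^{d-\theta}\big)\le2\exp(-cr^{n-2-2\theta}).
\end{equation}

Given $v$, let $\hat v$ be obtained by averaging $v$ over the cubes of a grid of side $\rho$ and rounding down to multiples of $r^{-2}$. By the Poincar\'e inequality, in $B_{3r/2}$ we have $\int|v-\hat v|\le C\rho V$ and $\int|D\hat v|\le CV$. So replacing $v$ by $\hat v$ changes $J_{\Lambda/r}$, $J_{2/w}$ and $\int\varphi|\nabla v_\ell|$ by at most $Cr^{-\theta}V$.

Take also an $r^{-\theta}$-net $\{\varphi_i\}$ of $\mathcal W$ in the uniform norm. Each $\varphi\in\mathcal W$ lies, for some $i$, between $(\varphi_i-r^{-\theta})^+$ and $\min\{\varphi_i+r^{-\theta},(1-|x|/r)^+\}$. These two functions belong to $\mathcal W$, and $J_t$ is monotone in $\varphi$.

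It is therefore enough to apply \eqref{conc} to $\exp(Cr^{6n\theta}\log r)$ pairs. As $6n\theta=3/5$ and $n-2-2\theta>9/10$, the total probability of failure is at most $Ce^{-\sqrt r}$. Outside this event, \eqref{EU} and \eqref{EL} hold without expectations for all $\varphi$ and $v$. We obtain \eqref{L} by taking $u=v$ in $J_{2/w}$. We obtain \eqref{U} because $\int\varphi|\nabla v_\ell|\le\int\varphi|Dv|+r^{-\theta}V$.
\end{proof}

We call the ball $B_r$ \emph{good} when this event occurs, and similarly for other centers. By homogeneity, \eqref{L} and \eqref{U} apply to bounded multiples of weights in $\mathcal W$. Suppose that $B_r$ is good and that $F$ is a minimizer in $B_{4r}$. If $0\le\varphi\le1$ vanishes outside $B_r$ and $|\nabla\varphi|\le C/r$, then \eqref{comp} and \eqref{U} give, for every $v$,
\begin{equation}\label{AM}
\int\varphi a|D\one_F|\le\gamma_r\int\varphi|Dv|+\Lambda\int|\nabla\varphi|\,|v-\one_F|+C\sigma V.
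\end{equation}
Together with \eqref{L}, this says that $(\one_F)_\ell$ almost minimizes the total variation.

\section{Regularity of flat minimizers}

We say that $F$ is $\eps$-\emph{flat} in $B_r(x)$ in the direction $\nu$ if, inside this ball,
$$\{z:(z-x)\cdot\nu<-\eps r\}\subset F\subset\{z:(z-x)\cdot\nu\le\eps r\}.$$
In this section we show that flatness passes to smaller scales for as long as the balls are good. The scheme is that of \cite{DS1}: a replacement, an improvement of flatness under a condition $\sigma\le\eps^C$, and an iteration.

\subsection{Minimal replacement}
A set $G$ is $\mu$-\emph{minimal} in a ball $B$ if
$$\Per(G,B)\le\Per(G',B)+\mu|G\triangle G'|\quad\text{whenever }G\triangle G'\Subset B.$$
We use the following classical fact. If $G$ is $\mu$-minimal and $\eps$-flat in $B_1$, with $\mu\le\eps\le\eps(n)$, then in $B_{1/2}$ its boundary is a graph with $C^{1,1/2}$ norm at most $C\eps$. Indeed, it is a $C^{1,\beta}$ graph of small norm by \cite{T}, see also \cite[Part III]{M}. Its mean curvature is bounded by $\mu$, so linear elliptic estimates apply.

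\begin{lem}\label{repl}
Let $B_r$ be good and let $F$ be a minimizer in $B_{4r}$. Rescale $B_r$ to $B_1$. There is a set $G$, $\sigma^{1/2}$-minimal in $B_{3/4}$, with $|(F\triangle G)\cap B_1|\le C\sigma^{1/2}$. If $r$ is large, each of $\p F\cap B_{2/3}$ and $\p G\cap B_{2/3}$ lies within distance $C\sigma^{1/(2n)}$ of the other boundary.
\end{lem}

\begin{proof}
Let $u$ be the rescaling of $(\one_F)_\ell$, so that $\int_{B_2}|u-\one_F|\le C\sigma$ and $|Du|(B_2)\le C$. Let $v$ minimize
$$|Dv|(B_2)+\sigma^{1/2}\int_{B_2}|v-\one_F|$$
among functions with values in $[0,1]$ that equal $u$ outside $B_{3/4}$. Take a cutoff $\varphi$ in $B_1$ with $\varphi=1$ in $B_{7/8}$. We use first the minimality of $v$, and then \eqref{L} and \eqref{AM}:
$$\int\varphi|Dv|+\sigma^{1/2}\int_{B_2}|v-\one_F|\le\int\varphi|Du|+C\sigma\le\int\varphi|Dv|+C\sigma.$$
Hence $\int_{B_2}|v-\one_F|\le C\sigma^{1/2}$. By the coarea formula, as in \cite{CE}, almost every set $\{v>t\}$ minimizes $\Per(\cdot)+\sigma^{1/2}|\cdot\triangle F|$ in $B_{3/4}$. We let $G$ be one of them with $1/3<t<2/3$. The last assertion follows from the volume density estimates for $F$ and $G$.
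\end{proof}

Thus $\Gamma$ obeys the comparison principle for the minimal surface equation up to errors that are powers of $\sigma$. It is a solution in the non-infinitesimal sense of \cite{DS1,DS2}.

\subsection{Improvement of flatness}
From now on all scales are powers of $2$. Let $\alpha:=\theta/(8n)$, fix a power of two $K\ge20n$, and let $r_0$ be a large constant. For $1\le i,j\le d$ define the trace free matrices
$$M_{ij}:=\tfrac12(e_i\otimes e_j+e_j\otimes e_i)-\delta_{ij}\,e_n\otimes e_n.$$
A dyadic cube with side $r\ge r_0$ and center $z$ is called \emph{regular} if $B_{Kr}(z)$ is good for $\Pi$, and also for the images of $\Pi$ under the maps $x\mapsto z+\exp(\pm r^{-\alpha}M_{ij})(x-z)$. The images will be needed in Section 4. These maps preserve volume, so a cube is irregular with probability at most $Ce^{-\sqrt r}$. This event is determined by $\Pi\cap B_{2Kr}(z)$.

Below, $F$ is an entire or a periodic minimizer. In the periodic case we assume that $N$ is large, and we only use cubes of side at most $r_N:=N/(16K)$.

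\begin{lem}\label{imp}
There are small constants $\eps_0,\tau>0$, with $\tau$ a power of $2$, such that the following holds. Let $x\in\Gamma$ lie in a regular cube of side $r$. Suppose that $F$ is $\eps$-flat in $B_r(x)$ in the direction $\nu$, with $r^{-2\alpha}\le\eps\le\eps_0$. Then $F$ is $\eps/2$-flat in $B_{\tau r}(x)$ in a direction $\nu'$ with $|\nu'-\nu|\le C\eps$.
\end{lem}

\begin{proof}
Apply Lemma \ref{repl} in $B_{Kr}(z)$, and then normalize so that $B_r(x)=B_1$ and $\nu=e_n$. We have $\sigma^{1/(2n)}\le Cr^{-4\alpha}\le C\eps^2$. So $G$ is $\eps$-minimal and $2\eps$-flat in $B_{3/4}$, and near the origin $\p G$ is the graph of a function $g$ with $\|g\|_{C^{1,1/2}}\le C\eps$. Since $0\in\Gamma$, we have $|g(0)|\le C\eps^2$. Every $y\in\Gamma\cap B_\tau$ then satisfies
$$|y_n-\nabla g(0)\cdot y'|\le C\eps\tau^{3/2}+C\eps^2\le\eps\tau/2,$$
if we choose first $\tau$ and then $\eps_0$ small.
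\end{proof}

\begin{cor}\label{iter}
Let $x\in\Gamma$, and let $F$ be $\eps$-flat in $B_R(x)$ in the direction $\nu$, with $\eps\le\eps_0/2$. Suppose that $r_0\le r\le R$ and that the dyadic cubes containing $x$ with side in $[r,R]$ are regular. Then $F$ is $C(\eps+r^{-2\alpha})$-flat in $B_r(x)$ in the same direction $\nu$.
\end{cor}

\begin{proof}
Let $R_k:=\tau^kR$ and $\eps_k:=2^{-k}\eps+R_k^{-2\alpha}$. While $R_k\ge r$ we have $\eps_k\le\eps_0$, and always $\eps_k/2\le\eps_{k+1}$. By induction, $F$ is $\eps_k$-flat in $B_{R_k}(x)$. The direction differs from $\nu$ by at most $C\sum_{j<k}\eps_j\le C(\eps+R_k^{-2\alpha})$.
\end{proof}

\subsection{Periodic minimizers}
We check that the iteration can be started, and that it is rarely interrupted.

\begin{lem}\label{top}
Let $F$ be a periodic minimizer, and suppose that all cubes of side $r_N$ are regular. Then $\osc_\Gamma x_n\le CN^{1-2\alpha}$.
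\end{lem}

\begin{proof}
Let $\gamma_0:=\gamma_{Kr_N}$, and let $\varphi_k$ be a partition of unity subordinate to the corresponding good balls. Apply \eqref{U} to $v=\one_{\{x_n<0\}}$ and $\varphi_k$ to get $u_k$, taking $u_k=v$ if the ball misses $\{x_n=0\}$. Comparing $F$ with the level sets of $\sum\varphi_ku_k$, we see that its energy is at most $(\gamma_0+C\sigma)N^d$.

Let $u:=(\one_F)_\ell$. We sum \eqref{L} over the boundedly many balls near $\Gamma$ and find
$$\int|\nabla u|\le(1+C\sigma)N^d.$$
Since $\int|\p_nu|\ge N^d$, it follows that $\int|\nabla_{x'}u|\le C\sigma^{1/2}N^d$. Let $g(x_n)$ be the horizontal average of $u$. The Poincar\'e inequality on $\T$ gives $\int|\one_F-g|\le C\sigma^{1/2}N^n$, and so $\int_\R\min\{g,1-g\}\le C\sigma^{1/2}N$.

The function $g$ goes from $1$ to $0$ with variation at most $1+C\sigma$. If $g(t)=1/2$, then $g\ge1/3$ to the left of $t$ and $g\le2/3$ to the right. Therefore $|F\triangle\{x_n<t\}|\le C\sigma^{1/2}N^n$, and we conclude by \eqref{dens}.
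\end{proof}

The surface depends on $\Pi$ and might seek out irregular cubes. A counting argument of lattice animal type, cf.\ \cite{CGGK}, shows that it cannot find many.

\begin{lem}\label{count}
Let $n_s$ be the number of irregular cubes of side $s\le r_N$ that meet the boundary of a periodic minimizer. Then $\EE\,n_s\lesssim N^ds^{-q}$ for every integer $q\ge1$.
\end{lem}

\begin{proof}
By \eqref{size} we may count cubes in $(\R/N\Z)^n$. By \eqref{dens} and \eqref{size}, $\Gamma$ meets at most $C(N/R)^d$ dyadic cubes of side $R$, for each $R\le N$. In particular we may assume that $s$ is large in terms of $q$. Put $R:=s^q$. If $R>\sqrt N$, then $\EE\,n_s\le CN^ne^{-\sqrt s}\lesssim s^{-q}$.

Otherwise let $k:=(N/R)^d\ge N^{d/2}$, and let $\mathcal A$ be the family of cubes of side $R$ that meet $\Gamma$. We can specify $\mathcal A$ by listing, from the top scale down, which children of each cube meeting $\Gamma$ also meet it. Since $\sum_j(N/2^jR)^d\le2k$, there are at most $C^k$ possible families.

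Each family contains at most $CkR^n$ cubes of side $s$. Among any $k$ of these, at least $ck$ are mutually independent. Hence the probability that some possible family contains $k$ irregular cubes is at most $(CR^ne^{-c\sqrt s})^k\le e^{-k}$. This gives $\EE\,n_s\le Ck+CN^ne^{-k}\le Ck$.
\end{proof}

\section{Proof of Theorem \ref{per}}

Throughout this section $F$ is a periodic minimizer. By \eqref{size} we may assume that $N$ is large. The scales $r,s$ lie in $[1,r_N]$.

\subsection{The stress}
Let $x\in\Gamma$ and let $\nu$ be the normal at $x$. If $a(x)<\Lambda$, set $z(x):=x-p$, where $p$ attains the minimum in \eqref{a} and ties are broken lexicographically in $x-p$. Otherwise set $z(x):=0$. Following Irving and Kirkwood \cite{IK}, we define a matrix valued measure $S$ by
\begin{equation}\label{S}
\int\Psi:dS:=\int_\Gamma\Big[a\,(I-\nu\otimes\nu):\Psi(x)+\int_0^1(\nabla f(z)\otimes z):\Psi(x-tz)\,dt\Big]d\HH^d.
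\end{equation}
It is supported within distance $1$ of $\Gamma$, and it is symmetric because $f$ is radial.

Let $\Phi_t$ be the flow of a vector field $X$, and move both $F$ and $\Pi$ by $\Phi_t$. The new weight at $\Phi_t(x)$ is at most $f(\Phi_t(x)-\Phi_t(p))$ if $a(x)<\Lambda$, and at most $\Lambda$ otherwise. Multiplying by the tangential Jacobian, we get an upper bound for the new energy density which is $C^2$ in $t$ and equals $a(x)$ at $t=0$. Its derivative at $t=0$ is the bracket in \eqref{S} with $\Psi=\nabla X$.

Let $A$ be the $d\times d$ matrix of measures
$$A_{ij}:=M_{ij}:S=S_{ij}-\delta_{ij}S_{nn},$$
and let $\pi(x):=x'$. We define
$$\gamma:=N^{-d}\,\EE A_{11}(\T\times\R),\qquad b:=\pi_\#A-\gamma I\,dx'.$$
For $y\in\T$ we set
$$D_r(y):=1+\osc\{x_n:\ x\in\Gamma,\ |x'-y|\le10r\},$$
$$\beta_r(y):=\sup\Big\{\Big|\int\psi\,db\Big|:\ \operatorname{supp}\psi\subset\mathcal B_{4r}(y),\ |\psi|+r|\nabla\psi|\le r^{-d}\Big\}.$$
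These fields are stationary in $y$. By \eqref{dens},
\begin{equation}\label{mass}
|S|(\mathcal B_{4r}(y)\times\R)\le Cr^{d-1}(r+D_r(y)).
\end{equation}

\subsection{Two estimates}
The proof uses only the two properties below, which we verify at the end of the section. Both hold for every $p<\infty$.

\medskip

(P1) {\it Flatness and averaged stress.} We have $1/2\le\gamma\le C$, and
$$\|D_r\|_p\lesssim r^{1-\alpha},\qquad\|\beta_r\|_p\lesssim r^{-\alpha}.$$

(P2) {\it Approximate equilibrium.} For each $y$ and $r$ there is a random variable $Z$, with $\|Z\|_p\lesssim1$, such that
$$\Big|\int\nabla X:dS\Big|\le Z\,r^{3d/4-1},\qquad X:=(-\p_n\omega,\ \dv_{x'}\omega).$$
Here $\omega$ is any $\R^d$-valued function with $|D^k\omega|\le r^{1-k}$ for $k\le n+4$, supported in a ball $B_{5r}((y,jr))$, $j\in\Z$, and then extended $N$-periodically in $x_n$.

\subsection{The linearized equation}
We introduce the height function
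$$h(x'):=\int_\R\big(\one_F(x',t)-\one_{\{t<0\}}\big)dt,$$
whose average over $\T$ is $\bar h$. Fix a radial $\eta\in C_c^\infty(\mathcal B_1)$ with $\int\eta=1$ and $\int|y|^2\eta=0$. Let $\eta_r:=r^{-d}\eta(\cdot/r)$ and $h_r:=h*\eta_r$. Since $h(x')$ lies between the lowest and the highest point of $\Gamma$ above $x'$, we have
\begin{equation}\label{hr}
|h_r(y')-x_n|+r|\nabla h_r(y')|\le CD_r(y)
\end{equation}
for $y'\in\mathcal B_{8r}(y)$ and $x\in\Gamma\cup\operatorname{supp}S$ with $x'\in\mathcal B_{8r}(y)$.

We say that $\phi$ is a \emph{test function at scale} $r$ if $\phi=\dv Y$, where $Y$ is supported in $\overline{\mathcal B}_{2r}$ and $|D^kY|\le Cr^{3-d-k}$ for $k\le n+6$. Thus $D^2\phi$ has size $r^{-d}$. The next lemma says that $\gamma\Delta h$ is a double divergence, up to a small error.

\begin{lem}\label{lin}
Let $0<\zeta\le1-\alpha$ and assume that
\begin{equation}\label{Hz}
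\|D_s\|_p\lesssim s^\zeta\qquad\text{for all $s$ and $p$}.
\end{equation}
There are stationary matrix fields $m_s$ on $\T$, with $\|m_s\|_p\lesssim s^{\zeta-\alpha}$, such that every test function $\phi$ at scale $r$ satisfies
\begin{equation}\label{lineq}
\Big\|\gamma\,\Delta\phi*h+\sum_{s\le r}D^2\phi*m_s\Big\|_p\lesssim r^{1-d/4}+r^{\zeta-\alpha}.
\end{equation}
In the sum, the matrix indices are contracted.
\end{lem}

\begin{proof}
By stationarity we evaluate at $y=0$. Let $\check\phi(x'):=\phi(-x')=\dv\check Y(x')$, and let $t:=x_n-h_r(0)$.

\smallskip

{\it Step 1: bending.} We claim that
\begin{equation}\label{bend}
\mathcal I:=\int t\,D^2\check\phi:dA\quad\text{satisfies}\quad\|\mathcal I\|_p\lesssim r^{1-d/4}+r^{\zeta-\alpha}.
\end{equation}
Let $\omega$ be $\check Y+\frac12t^2\nabla\check\phi$ multiplied by a cutoff in $t$ that equals $1$ for $|t|\le r$ and vanishes for $|t|\ge2r$. For $|t|\le r$, the associated field is
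$$X=\big(-t\nabla\check\phi,\ \check\phi+\tfrac12t^2\Delta\check\phi\big).$$
Since $S$ is symmetric, the terms containing first derivatives of $\check\phi$ cancel, and
$$\nabla X:S=-t\,D^2\check\phi:A+\tfrac12t^2\sum_{i\le d}\p_i\Delta\check\phi\;S_{in}.$$
If $D_r\le cr$, then \eqref{hr} gives $|t|<r$ on the part of $\operatorname{supp}S$ above $\mathcal B_{8r}$. We apply (P2) to $cr^{d-2}\omega$ and use \eqref{mass}. This yields
$$|\mathcal I|\le CZr^{1-d/4}+CD_r^2/r.$$
Note that $2\zeta-1\le\zeta-\alpha$. If $D_r>cr$, then \eqref{mass} gives $|\mathcal I|\le CD_r^2/r$ directly. This proves \eqref{bend}.

\smallskip

{\it Step 2: separation of scales.} Define measures on $\T$ by
$$b_1:=\pi_\#\big((x_n-h_1)A\big)-\gamma(h-h_1)I\,dx',\qquad b_s:=(h_{s/2}-h_s)\,b\quad(s\ge2).$$
Their sum over $s\le r$ telescopes to $\pi_\#((x_n-h_r)A)-\gamma(h-h_r)I\,dx'$. Since $\int\Delta\phi=0$, we obtain
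\begin{equation}\label{tele}
\mathcal I=\gamma(\Delta\phi*h)(0)+\sum_{s\le r}(D^2\phi*b_s)(0)+\int(h_r-h_r(0))\,D^2\check\phi:db.
\end{equation}
By \eqref{hr}, the last term is at most $CD_r\beta_r$. Its $L^p$ norm is $\lesssim r^{\zeta-\alpha}$ by H\"older's inequality.

Let $\psi$ be supported in $\mathcal B_{2s}(y)$, with $|\psi|+s|\nabla\psi|\le s^{-d}$. In the same way, $|\int\psi\,db_s|\le CD_s(y)\beta_s(y)$ for $s\ge2$. For $s=1$, \eqref{mass} gives the bound $CD_1(y)^2$. Hence
\begin{equation}\label{bs}
\Big\|\int\psi\,db_s\Big\|_p\lesssim s^{\zeta-\alpha}.
\end{equation}
In particular $m_s:=\eta_s*b_s$ has the required moments.

The kernel $D^2\phi-D^2\phi*\eta_s$ is supported in $\mathcal B_{3r}$. It is bounded by $Csr^{-d-1}$, and its gradient by $Cr^{-d-1}$. We split it into $C(r/s)^d$ pieces by a partition of unity at scale $s$, and apply \eqref{bs} to each piece:
$$\|D^2\phi*(b_s-m_s)\|_p\lesssim(s/r)\,s^{\zeta-\alpha}.$$
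These errors add up to $\lesssim r^{\zeta-\alpha}$. Now \eqref{lineq} follows from \eqref{bend} and \eqref{tele}.
\end{proof}

\subsection{Conclusion of the proof}
Since $\eta_r-\eta_{2r}$ is radial with zero integral, it equals $\Delta\phi_r$ for a radial $\phi_r$ supported in $\mathcal B_{2r}$. The second moment condition on $\eta$ gives $\int\phi_r=0$. Hence $\phi_r$ is the divergence of a radial field supported in $\mathcal B_{2r}$. Thus $\phi_r$ and $r\p_i\phi_r$ are test functions at scale $r$, and
$$\Delta\phi_r*h=h_r-h_{2r}.$$
At the top scale, $h_{r_N}-\bar h=\Delta\dv Y*h$, where $Y:=\nabla\Delta^{-2}(\eta_{r_N}-N^{-d})$ on $\T$. By a partition of unity, $\dv Y$ and $r_N\p_i\dv Y$ are sums of boundedly many translates of test functions at scale $r_N$.

\smallskip

{\it Proof of \eqref{rough}.} By (P1), \eqref{Hz} holds with $\zeta=1-\alpha$. Assume that it holds for some $\zeta\le1-\alpha$, and let $\max\{\zeta-\alpha,1-d/4,0\}<\zeta'<1$. By Lemma \ref{lin} and the triangle inequality,
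$$\|h_r-h_{2r}\|_p+r\|\nabla(h_r-h_{2r})\|_p\lesssim r^{\zeta'}.$$
The same bound holds for $h_{r_N}-\bar h$ with $r=r_N$. Summing over the scales below $r$ and above $r$, respectively, we get
$$\|h_1-h_r\|_p\lesssim r^{\zeta'},\qquad\|\nabla h_r\|_p\lesssim r^{\zeta'-1}.$$
So $\|h_1(y)-h_1(0)\|_p\lesssim r^{\zeta'}$ for $|y|\le10r$. By \eqref{hr}, $D_r(0)$ is at most a constant times the maximum of $|h_1(y)-h_1(0)|+D_1(y)$ over $Cr^d$ such points. Hence $\|D_r\|_p\lesssim r^{\zeta'+d/p}$.

As $p$ is arbitrary, \eqref{Hz} holds with every exponent larger than $\zeta'$. After finitely many steps we reach any $\zeta>\max\{0,1-d/4\}$. Since $1-d/4=(5-n)/4$, this proves \eqref{rough} for $r\le r_N$. Larger $r$ follow by a finite covering.

\smallskip

{\it Proof of \eqref{local}.} Let $d\ge5$. We can now apply Lemma \ref{lin} with $\zeta=\alpha/2$. The right hand side of \eqref{lineq} is then summable over $r$, and so is $\|m_s\|_p$ over $s$. In particular $\|h_{r_N}-\bar h\|_p\lesssim1$. Adding up the scales, we find
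$$\|h_1-\bar h\|_p\lesssim1+\sum_s\|k_s*m_s\|_p,\qquad k_s:=\sum_{s\le r<r_N}D^2\phi_r.$$
The functions $D^2\phi_r$ are dyadic dilates of one $C_c^\infty$ function of mean zero. By the Mikhlin multiplier theorem, convolution with $k_s$ is bounded on $L^p(\T)$ for $1<p<\infty$, uniformly in $s$ and $N$. By stationarity, $\|k_s*m_s\|_p\lesssim\|m_s\|_p\lesssim s^{-\alpha/2}$. Therefore $\|h_1-\bar h\|_p\lesssim1$, and \eqref{local} follows from \eqref{hr} with $r=1$.

\subsection{Verification of (P1)}
Suppose first that all cubes of side $r_N$ are regular. Given $y\in\T$, choose $x\in\Gamma$ with $x'=y$. Let $r_*(y)\ge r_0$ be the smallest scale such that all dyadic cubes containing $x$ with side in $[r_*,r_N]$ are regular. If some cube of side $r_N$ is irregular, which has probability at most $Ce^{-c\sqrt N}$, we set $r_*:=N$. By Lemma \ref{count},
\begin{equation}\label{rstar}
\EE\,N^{-d}\int_\T r_*^p\,dy\lesssim1+N^{-d}\sum_ss^{p+d}\,\EE\,n_s\lesssim1.
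\end{equation}

Let $r_*(y)\le r\le r_N$. By Lemma \ref{top} and Corollary \ref{iter}, every $\tilde x\in\Gamma$ satisfies $|\tilde x_n-x_n|\le C(r+|\tilde x-x|)^{1-2\alpha}$. Consequently
\begin{equation}\label{col}
|\tilde x_n-x_n|\le Cr^{1-2\alpha}\qquad\text{if }\tilde x\in\Gamma,\ |\tilde x'-y|\le4Kr.
\end{equation}
We claim that, for $\psi$ supported in $\mathcal B_{4r}(y)$ with $|\psi|+r|\nabla\psi|\le1$,
\begin{equation}\label{LLN}
\Big|\int\psi(x')\,dA-\gamma_{Kr}I\int\psi\Big|\le Cr^{d-\alpha}.
\end{equation}

We may assume that $\psi\ge0$. Place the origin at the center of the cube of side $r$ that contains $x$, and let $P$ be the half-space below the height $x_n$. Extend $\psi$ by a vertical cutoff to a weight $\varphi$ supported in $B_{6r}(x)$, with $\varphi=\psi$ within distance $r$ of $\p P$. By \eqref{col} and \eqref{AM} with $v=\one_P$,
\begin{equation}\label{up}
\int\varphi a|D\one_F|\le\gamma_{Kr}\int\psi+Cr^{d-2\alpha}.
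\end{equation}

Let $t:=\pm r^{-\alpha}$ and $L:=\exp(tM_{ij})$. Let $\tilde\varphi:=\varphi\circ L^{-1}$, and let $\tilde a$ be the weight generated by $L\Pi$. We expand in $t$ the upper bound described after \eqref{S}. Since $|\nabla\varphi|\le C/r$, this gives
\begin{equation}\label{mid}
\int\tilde\varphi\,\tilde a|D\one_{LF}|\le\int\varphi a|D\one_F|+t\int\psi\,dA_{ij}+Cr^{d-2\alpha}.
\end{equation}
The ball $B_{Kr}$ is good for $L\Pi$. Let $e$ be the outer normal of $LP$. We use \eqref{L}, integrate by parts, and replace $(\one_{LF})_\ell$ by $\one_{LP}$ by means of \eqref{col}:
\begin{equation}\label{low}
\int\tilde\varphi\,\tilde a|D\one_{LF}|\ge\gamma_{Kr}\int_{LP}\p_e\tilde\varphi-Cr^{d-2\alpha}=\gamma_{Kr}|L^{-T}e_n|\int\psi-Cr^{d-2\alpha}.
\end{equation}
Here $|L^{-T}e_n|=1+t\delta_{ij}+O(t^2)$. Combining \eqref{up}--\eqref{low}, we obtain
$$t\Big(\int\psi\,dA_{ij}-\gamma_{Kr}\delta_{ij}\int\psi\Big)\ge-Cr^{d-2\alpha}$$
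for both signs of $t$. This is \eqref{LLN}.

If $r<r_*(y)$, then $D_r(y)\le Cr_*(y)$, by \eqref{col} at scale $r_*$ or by \eqref{size}. By \eqref{mass}, the left hand side of \eqref{LLN} is then at most $Cr^dr_*(y)$. We now average over $y$, and use stationarity, \eqref{rstar} and $r_*\one_{\{r_*>r\}}\le r_*^2/r$. We obtain the two moment bounds in (P1), with $\gamma_{Kr}$ in place of $\gamma$ in the definition of $b$.

Finally, stationarity gives $\EE\int\psi\,dA_{11}=\gamma\int\psi$. Hence $|\gamma-\gamma_{Kr}|\le Cr^{-\alpha}$, and we may replace $\gamma_{Kr}$ by $\gamma$. The choice $r=r_N$ shows that $1/2\le\gamma\le C$.

\subsection{Verification of (P2)}
Let $p\ge2$, and let $\mathcal M(\Pi)$ denote the minimal energy. Fix a ball $B$ of radius $6r$ in $(\R/N\Z)^n$, and let $\mathcal E$ be the event that $\Gamma$ comes within distance $1$ of $B$. By \eqref{dens} and \eqref{size}, the $7r$-neighborhood of $\Gamma$ has volume at most $CrN^d$. Translation invariance then gives
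\begin{equation}\label{meet}
\mathbb P(\mathcal E)\le Cr/N.
\end{equation}

\smallskip

{\it Step 1: concentration.} We use the martingale method of Kesten \cite{K}. Write $F$ as a function of $\Pi$ and an independent random variable. Let $\mathcal F_0$ be generated by this variable and by $\Pi\setminus B$. Divide $B$ into pieces $Q_i$ by the unit grid, and let $\mathcal F_i$ reveal in addition $\Pi$ in $Q_1,\dots,Q_i$. Let $I_i$ be the indicator that $\Gamma$ comes within distance $1$ of $Q_i$. By \eqref{dens} and \eqref{size}, $\sum I_i\le Cr^d\one_{\mathcal E}$.

Resampling $\Pi$ in $Q_i$ raises the energy of $F$ by at most $CI_i$. The same is true with the old and new configurations exchanged. Thus the increments $\Delta_i$ of the martingale $\EE[\mathcal M|\mathcal F_i]$ are bounded, and
$$\Delta_i^2\le C|\Delta_i|\le C\big(\EE[I_i|\mathcal F_i]+\EE[I_i|\mathcal F_{i-1}]\big).$$
We apply two inequalities from \cite{B}: $\|\sum\Delta_i\|_p^2\lesssim\|\sum\Delta_i^2\|_{p/2}$, and $\|\sum\EE[I_i|\mathcal G_i]\|_{p/2}\lesssim\|\sum I_i\|_{p/2}$ for any filtration $\mathcal G_i$. With \eqref{meet} they give
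\begin{equation}\label{kes}
\EE\big|\mathcal M-\EE[\mathcal M|\mathcal F_0]\big|^p\lesssim r^{dp/2}\,r/N.
\end{equation}

\smallskip

{\it Step 2: one vector field.} Let $X$ be deterministic, divergence free and supported in $B$, with $|D^kX|\le r^{-k}$ for $k\le2$. Its flow $\Phi_t$ preserves volume and fixes the complement of $B$. So $\Phi_t\Pi$ and $\Pi$ have the same law given $\mathcal F_0$, and \eqref{kes} yields
$$\EE|\mathcal M(\Phi_t\Pi)-\mathcal M(\Pi)|^p\lesssim r^{dp/2}\,r/N.$$
For $|t|\le r$ we have $|\p_t\nabla\Phi_t|\le C/r$ and $|\p_t^2\nabla\Phi_t|\le C/r^2$. We use $\Phi_tF$ as a competitor in the medium $\Phi_t\Pi$, and obtain
$$\mathcal M(\Phi_t\Pi)\le\mathcal M(\Pi)+t\int\nabla X:dS+Ct^2r^{d-2}\one_{\mathcal E}.$$
The choice $t=\pm r^{1-d/4}$ leads to
\begin{equation}\label{force}
\EE\Big|\int\nabla X:dS\Big|^p\lesssim r^{(3d/4-1)p}\,r/N.
\end{equation}

\smallskip

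{\it Step 3: all vector fields.} Let $\omega$ be as in (P2), and let $B:=B_{6r}((y,jr))$. Expand $\omega$ in a Fourier series on the cube circumscribed about $B$. Multiply the series by a fixed cutoff supported in $B$ and equal to $1$ on $B_{5r}((y,jr))$.

The coefficient of the mode $k\in\Z^n$ is at most $Cr(1+|k|)^{-n-4}$. The field associated with $r$ times this truncated mode is at most $C(1+|k|)^3$ times a field as in Step 2. Let $Z_j$ be the supremum of $r^{1-3d/4}|\int\nabla X:dS|$ over all such $\omega$. Since $\sum(1+|k|)^{-n-1}<\infty$, Minkowski's inequality and \eqref{force} give $\EE Z_j^p\lesssim r/N$. Modulo the period there are $N/r$ values of $j$, so $Z:=\max_jZ_j$ satisfies $\|Z\|_p\lesssim1$.

This proves (P2), and with it Theorem \ref{per}. \qed

\section{Entire minimizers}

It remains to let $N\to\infty$. We recenter the surface at a height that depends on the medium, so we must check that the limiting medium is still Poisson.

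\begin{proof}[Proof of Theorem \ref{main}]
Let $F$ be a periodic minimizer and let $k:=\lfloor\bar h\rfloor$. Let $(\Pi_N,F_N)$ be the lift to $\R^n$ of $(\Pi-ke_n,F-ke_n)$. Its law is invariant under horizontal translations.

Let $g$ be a bounded function of the configuration in a fixed ball, and let $\bar g$ be its Poisson expectation. For $0\le j<N$, the average
$$g_j:=N^{-d}\int_\T g(\Pi-(y,j))\,dy$$
has mean $\bar g$ and variance $O(N^{-d})$, once $N$ is large. By horizontal invariance,
$$|\EE\,g(\Pi_N)-\bar g|^2\le\EE\max_j|g_j-\bar g|^2=O(N^{1-d}).$$
Thus $\Pi_N$ converges in law to the Poisson process.

By \eqref{dens}, the sets $F_N$ lie in a compact subset of $L^1_{loc}$. Along a subsequence, $(\Pi_N,F_N)$ therefore converges in law to a horizontally invariant pair $(\Pi,F)$. We may realize the convergence almost surely. The weights then converge locally uniformly. Let $F'$ be a compact perturbation of $F$, and pass to the limit in \eqref{comp} with $u=\one_{F'}$ and $\varphi=1$ near $F\triangle F'$. This shows that $F$ is an entire minimizer.

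The condition $H\le t$ is closed in $L^1_{loc}$, so \eqref{local} gives $\mathbb P(H>t)\lesssim t^{-p}$ for all $p$. The last assertion of the theorem follows for $\nu=e_n$ from horizontal invariance and the Borel--Cantelli lemma. For other $\nu$ it follows by rotation.
\end{proof}

We end with the Bernstein theorem announced in the introduction. For $n=6,7$ it complements Theorem \ref{main}.

\begin{thm}\label{bern}
Let $3\le n\le7$. Almost surely, for every entire minimizer $F$ and every $x\in\p F$ there is a direction $\nu$ such that $F$ is $Cr^{-2\alpha}$-flat in $B_r(x)$ in the direction $\nu$ for all large $r$.
\end{thm}

\begin{proof}
By the Borel--Cantelli lemma, almost surely all large dyadic cubes containing any given point are regular. By Lemma \ref{repl}, a blow-down of $F$ is, in each ball, a limit of $\mu$-minimal sets with $\mu\to0$. Hence it minimizes the Euclidean perimeter. It is nontrivial by \eqref{dens}, and since $n\le7$ it is a half-space \cite{M}.

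By \eqref{dens} again, there are a direction $\nu$ and scales $R_k\to\infty$ such that $F$ is $\eps_k$-flat in $B_{R_k}(x)$ in the direction $\nu$, with $\eps_k\to0$. We apply Corollary \ref{iter} and let $k\to\infty$.
\end{proof}

\end{document}
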